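\documentclass[twoside,12pt,leqno]{amsproc}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,booktabs}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fg}{\mathfrak{g}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\title[Flag-transitive generalised hexagons]{Groups that are Transitive on the Flags\\ of a Generalised Hexagon}
\author{Claude}
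\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, with at most finitely many exceptions, a finite thick generalised hexagon with a flag-transitive collineation group is a split Cayley hexagon, a twisted triality hexagon, or the dual of one of these. We assume neither primitivity nor any condition on the parameters. The proof uses an analogue for hexagons of Baer's theorem on involutions, the Borel--Tits theorem, and the classification of the finite simple groups.
\end{abstract}

\maketitle

\section{Introduction}

In 1959 Ostrom and Wagner~\cite{OW} showed that a finite projective plane with a $2$-transitive collineation group is Desarguesian. Much work since then has asked how little symmetry is needed to force a finite generalised polygon to be classical. The Moufang condition suffices, by Fong and Seitz~\cite{FS}, and the distance-transitive polygons were determined by Buekenhout and Van Maldeghem~\cite{BVM94}. The classification under the far weaker hypothesis of flag-transitivity is Problem~7 in~\cite[Appendix~E]{VM}. For planes, Kantor~\cite{K} reduced it to the case of a group acting regularly on flags. For quadrangles, the expected answer is the subject of a conjecture of Kantor. Giudici, Glasby and Praeger~\cite{GGP} found the flag-transitive groups of the classical quadrangles, as an application of their classification of groups transitive on subspaces, and Burness, Feng and Lu~\cite{BFL} have recently proved the conjecture for groups that are primitive on both points and lines.

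The known finite thick hexagons are the \emph{classical} ones, whose points and lines are the maximal parabolic subgroups of $G_2(q)$ or ${}^3D_4(q)$. It is conjectured that there are no other flag-transitive examples (see~\cite{SVM}). Schneider and Van Maldeghem~\cite{SVM} showed that a flag-transitive group which is primitive on points and lines is almost simple of Lie type, and Bamberg et al.~\cite{BGPPS} reached this conclusion from point-primitivity alone. Some point-primitive actions of groups of Lie type were excluded in~\cite{MP,GPP}, and point-transitive actions of sporadic and certain other small groups were treated in~\cite{BVM93}.

In this paper we prove the conjecture for all sufficiently large hexagons, with no primitivity assumption.

\begin{theorem}\label{T:main}
There is a constant $c$ with the following property. Let $\Gamma$ be a finite thick generalised hexagon of order $(s,t)$ with $st>c$, and let $G$ be a flag-transitive group of collineations of $\Gamma$. Then the socle of $G$ is $G_2(q)$ or ${}^3D_4(q)$ for some $q$, and $\Gamma$ is, up to duality, the classical hexagon of this group.
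\end{theorem}

Our first tool is the following result, which holds for all finite hexagons. The terminology is explained in Subsection~\ref{S:weak}.

\begin{theorem}\label{T:inv}
Let $z$ be a collineation of order $2$ of a finite thick generalised hexagon of order $(s,t)$. Then $z$ fixes a flag, and one of the following holds:
\begin{enumerate}[{\rm (a)}]
\item $st$ is even and $\Fix(z)$ is a tree; or
\item $st$ is odd and $\Fix(z)$ is a full digonal subhexagon; or
\item $\Fix(z)$ is a weak hexagon of order $(s',t')$, where $s't'>1$ and $(s't')^2\le st\le 6(s't')^3$. If $s$ and $t$ are not both even, then also $s'^3\le s^2$ and $t'^3\le t^2$.
\end{enumerate}
\end{theorem}

Since $G$ need not be primitive, lists of maximal subgroups are of little help. Instead, once we know that the socle $T$ of $G$ is of Lie type in characteristic $p$, we study a Sylow $p$-subgroup $R$ of the stabiliser in $T$ of a flag. The normaliser of $R$ is flag-transitive on the fixed subgraph of $R$, and the Borel--Tits theorem turns this into an induction on the rank. Table~\ref{T:cases} shows where each case is treated. Only the first gives examples.

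\begin{table}[!ht]
\caption{Guide to the cases. Here $U$ is a Sylow $p$-subgroup of $T$ containing $R$.}\label{T:cases}
\begin{tabular}{lll}
\toprule
$R$ & Conditions & Result\\
\midrule
$R=U$ & & Proposition~\ref{P:U}\\
$1\ne R\ne U$ & $p\mid st$ & Proposition~\ref{P:st}\\
$R=1$ & & Proposition~\ref{P:R1}\\
$1\ne R\ne U$ & $p\nmid st$, $p$ odd & Proposition~\ref{P:odd}\\
$1\ne R\ne U$ & $p\nmid st$, $p=2$ & Proposition~\ref{P:even}\\
\bottomrule
\end{tabular}
\end{table}

The paper is arranged as follows. Section~\ref{S:not} contains notation and preliminary lemmas, and Theorem~\ref{T:inv} is proved in Section~\ref{S:inv}. In Section~\ref{S:red} we reduce to groups of Lie type of bounded rank, and in Section~\ref{S:L2} we deal with $\PSL_2(q)$ for odd $q$. The cases of Table~\ref{T:cases} occupy Sections~\ref{S:par}--\ref{S:coprime}, and the proof is completed in Section~\ref{S:end}.

\begin{remark}
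We do not compute $c$, and we do not exclude non-classical examples with $st\le c$. We do not expect any to exist.
\end{remark}

\begin{remark}
Several ideas are borrowed. The trace formulas of Section~\ref{S:inv} are of the kind introduced by Benson~\cite{Ben} and extended to hexagons in~\cite{TTV,PTV}. It follows from~\cite{PTV} that an involution fixes a point or a line. We combine these formulas with the Brauer construction~\cite{Br}. Lemma~\ref{L:comm}(b) is essentially~\cite[Lemma~3.2(iii)]{SVM}. The use of involutions and of chains of fixed subgeometries is modelled on the theory of planes~\cite{OW,K,Gill}.
\end{remark}

\section{Notation and preliminaries}\label{S:not}

\subsection{Weak hexagons}\label{S:weak}

We identify a geometry with its incidence graph. A \emph{weak hexagon} is a finite bipartite graph of diameter $6$ and girth $12$. The vertices in the two parts are \emph{points} and \emph{lines}, the edges are \emph{flags}, and the $12$-cycles are \emph{apartments}. It has \emph{order} $(s,t)$ if lines have degree $s+1$ and points have degree $t+1$, and it is \emph{thick}, or a \emph{hexagon}, if all degrees are at least $3$. A \emph{collineation} is an automorphism preserving the two parts. Given $(s,t)$, we put
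\begin{gather*}
u=\sqrt{st},\qquad \kappa=(s+1)(t+1),\qquad w=1+st+s^2t^2,\\
w_\pm=u^2\pm u+1,\qquad \theta_\pm=s+t\pm u.
\end{gather*}
Thus $w=w_+w_-$ and $\kappa-\theta_\pm=w_\mp$. The following facts can be found in~\cite[Chapter~1]{VM}, \cite[Section~6.5]{BCN} and~\cite{HP}.

\smallskip
(H1) A hexagon has an order. A weak hexagon which is not thick is of one of two kinds. A \emph{planar} one is obtained from a projective plane of order $n$ by subdividing each edge of the incidence graph once; it has order $(1,n)$ or $(n,1)$. A \emph{digonal} one is obtained from $K_{a+1,b+1}$, where $a,b\ge1$, by replacing each edge by a path of length $3$; the original vertices are its \emph{hubs}. Unless it is an apartment, its hubs are uniquely determined and it has no order. A digonal subhexagon of $\Delta$ is \emph{full} if it contains all neighbours in $\Delta$ of its hubs.

We call $\Delta$ \emph{rich} if it is thick or planar, and then write $v(\Delta)$ for the product of its two parameters. If two vertices of degree at least $3$ are at a distance not divisible by $3$, then $\Delta$ is rich.

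\smallskip
(H2) A weak hexagon of order $(s,t)$ has $(s+1)w$ points, $(t+1)w$ lines and $\kappa w$ flags. So a rich $\Delta$ has between $v(\Delta)^3$ and $6v(\Delta)^3$ flags. Any bipartite graph of girth at least $12$ with degrees $s+1$ and $t+1$ has at least $\kappa w$ edges.

\smallskip
(H3) In a hexagon, $u$ is an integer (Feit--Higman), and $s\le t^3$ and $t\le s^3$ (Haemers--Roos). Hence $w_+$ and $w_-$ are coprime odd integers, and $9\nmid w$.

\smallskip
(H4) If $\Delta'$ is properly contained in $\Delta$ and both are rich, then $v(\Delta')^2\le v(\Delta)$. This is due to Thas~\cite{Th} for thick $\Delta$, and to Bruck for planar $\Delta$.

\smallskip
(H5) For a collineation group $X$, let $\Fix(X)$ be the subgraph of fixed vertices. If it contains a flag, then it is connected, and is a weak hexagon or a tree. Such a tree has a \emph{centre}, a vertex which is fixed by every collineation preserving the tree and is within distance $3$ of all its vertices. (If the middle of the tree is an edge, take the point of that edge.)

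\smallskip
(H6) A collineation of a planar weak hexagon is a collineation or a correlation of the plane. If it has order $2$, then it is one of the following: an elation, with $n$ even and a tree as fixed subgraph; a homology, with $n$ odd and a full digonal fixed subgraph; a Baer involution, fixing a subplane of order $\sqrt n$; or a polarity. A polarity fixes no flag of the weak hexagon, and has between $n+1$ and $n^{3/2}+1$ absolute points.

\subsection{Some useful lemmas}

\begin{lemma}\label{L:comm}
Let $(x,\ell)$ be a flag of a weak hexagon, and let $a,b$ be commuting collineations with $x\ne x^a\in\ell$.
\begin{enumerate}[{\rm (a)}]
\item If $b$ fixes $x$, then $b$ fixes $\ell$.
\item If $x\ne x^b\in\ell'$ for a line $\ell'\ne\ell$ on $x$, then $x^{ab}=x$ and $\ell^a\ne\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), $b$ fixes $x$ and $x^a$. In (b), $x^{ab}$ is collinear with both $x^a$ and $x^b$, and $x$ is the only such point. So $\ell'^a$ contains $x^a$ and $x$, whence $\ell'^a=\ell$.
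\end{proof}

\begin{lemma}\label{L:plane}
Let $X$ be flag-transitive on a planar weak hexagon arising from a plane of order $n$. Then either the plane is Desarguesian and $X$ is almost simple with socle $\PSL_3(n)$, or $X$ is soluble and regular on flags, and has a unique minimal normal subgroup, of prime order $n^2+n+1$.
\end{lemma}

\begin{proof}
The collineations of the plane in $X$ form a flag-transitive subgroup $X^+$ of index $2$. By Kantor~\cite[Theorem~A]{K}, either the plane is Desarguesian and $X^+\ge\PSL_3(n)$, or $X^+$ is a Frobenius group of odd order $(n^2+n+1)(n+1)$ with $n^2+n+1$ prime. No polarity centralises $X^+$, as otherwise every flag of the plane would be absolute. The result follows.
\end{proof}

In the second case we say that $X$ is of \emph{Frobenius type}.

\begin{lemma}\label{L:witt}
Let $G$ be flag-transitive on a hexagon, let $T\trianglelefteq G$, and let $R$ be a Sylow subgroup of the stabiliser in $T$ of a flag. If $D\le R$ is weakly closed in $R$ with respect to $G$, then $N_G(D)$ is flag-transitive on $\Fix(D)$.
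\end{lemma}

\begin{proof}
Let $F$ be the flag. If $D$ fixes $F^g$, then $D^{g^{-1}h}\le R$ for some $h\in T_F$. So $g^{-1}h$ normalises $D$, and maps $F^g$ to $F$.
\end{proof}

\begin{lemma}\label{L:ab}
Let $E$ be an abelian collineation group of a rich weak hexagon $\Delta$, and let $v=v(\Delta)$.
\begin{enumerate}[{\rm (a)}]
\item $E$ has at least $v^{1/4}/2$ orbits on flags.
\item If $\Delta$ is thick, then $|E|\le v^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{L:comm}(a), each flag $(x,\ell)$ has $E_x\le E_\ell$ or $E_\ell\le E_x$. So an orbit on flags is no longer than some orbit on points or lines, and there are more than $\min(s,t)$ orbits. For thick $\Delta$ now use (H3). For planar $\Delta$, the same argument in the plane gives at least $(n+1)/2$ orbits.

(b) Let $E_0$ be the pointwise stabiliser of an apartment and of one further neighbour of each of two adjacent vertices of it. Then $|E:E_0|\le v^{O(1)}$ and $\Fix(E_0)$ is thick. Choose $E_0>E_1>\dots>E_k=1$, with $E_{i+1}$ maximal among the subgroups of $E_i$ having a larger fixed subgraph, and put $v_i=v(\Fix(E_i))$. Then $E_i$ preserves $\Fix(E_{i+1})$, and $E_{i+1}$ is the stabiliser in $E_i$ of one of its flags. So $|E_i:E_{i+1}|\le 6v_{i+1}^3\le v_{i+1}^5$. By (H4), $\prod v_i\le v^2$, and so $|E_0|\le v^{10}$.
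\end{proof}

\section{Involutions}\label{S:inv}

Let $\Gamma$ be a hexagon of order $(s,t)$, and let $M$ be the matrix, indexed by points, which counts walks of length $2$. Its eigenvalues are $\kappa$ (on the constant vectors), $\theta_+$, $\theta_-$ and $0$, and the last has multiplicity $s^3w/(s^2+st+t^2)$. The same is true for a planar weak hexagon. Let $\chi_\pm$ be the integer-valued character of the collineation group on the $\theta_\pm$-eigenspace.

For a collineation $g$, let $n_i$ be the number of points $x$ at distance $2i$ from $x^g$. Computing the traces of $gM$ and $gM^2$ gives
\begin{align}
(t+1)n_0+n_1&=\kappa+\theta_+\chi_+(g)+\theta_-\chi_-(g),\label{E:1}\\
(t+1)(s+t+1)n_0+(s+2t+1)n_1+n_2&=\kappa^2+\theta_+^2\chi_+(g)+\theta_-^2\chi_-(g).\label{E:2}
\end{align}
Let $M_g$ be the matrix defined like $M$ for the graph $\Fix(g)$.

\begin{lemma}\label{L:brauer}
Let $g$ have prime order $r$, and let $\lambda\in\F_r$. The trace of $g$ on the sum of the eigenspaces of $M$ whose eigenvalues reduce to $\lambda$ is equal to the algebraic multiplicity of $\lambda$ as an eigenvalue of $M_g$ modulo $r$.
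\end{lemma}

\begin{proof}
Let $V$ be the permutation module on points over the $r$-adic integers $\Z_r$. The projection $e$ onto the given sum is a polynomial in $M$ over $\Z_r$. As a $\langle g\rangle$-module, $V$ is a direct sum of trivial and regular modules, and by the Krull--Schmidt theorem so is $eV$. Hence the trace of $g$ on $eV$ is the number of trivial summands, which is the dimension of $\hat H^0(\langle g\rangle,eV)$. Now $\hat H^0(\langle g\rangle,V)$ is the $\F_r$-space on the fixed points. On it $M$ acts as $M_g$, and $e$ acts as the projection onto the generalised $\lambda$-eigenspace.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T:inv}$]
Let $z$ fix $f_P$ points, $f_L$ lines and $f_F$ flags. If $x$ and $x^z$ are at distance less than $6$, then $z$ fixes the vertex midway between them. Therefore
\[
n_0=f_P,\qquad n_1=(s+1)f_L-f_F,\qquad n_2=s\big((t+1)f_P-f_F\big).
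\]
Put $k=\chi_+(z)+\chi_-(z)$. Subtracting \eqref{E:2} from $2(s+t)$ times \eqref{E:1} gives
\begin{equation}\label{E:3}
(s^2+st+t^2)k=(s^2-1)(t^2-1)+(t^2-1)f_P+(s^2-1)f_L+f_F,
\end{equation}
or equivalently
\begin{equation}\label{E:4}
stk=s^2t^2+t^2(f_P-1-k)+s^2(f_L-1-k)+(f_F-f_P-f_L+1).
\end{equation}
If $s$ and $t$ are not both even, then $\theta_\pm$ are odd and $\kappa$ is even. By Lemma~\ref{L:brauer}, $k$ is then the number of eigenvalues of $M_z$ which are nonzero modulo $2$. As $k>0$ by \eqref{E:3}, we have $f_F>0$. If $s$ and $t$ are both even, then the number of flags is odd, and again $f_F>0$.

Each vertex of $\Fix(z)$ has degree of the same parity as in $\Gamma$. So if $\Fix(z)$ is a tree, then $st$ is even and (a) holds. By (H5) two cases remain.

\smallskip
{\sc Case} $\Fix(z)$ is digonal. Some points and some lines have degree $2$, so $s$ and $t$ are odd. Let there be $b+1$ hub points and $a+1$ hub lines, so that $a\le t$ and $b\le s$ are odd. Then $f_P=(a+2)(b+1)$, $f_L=(a+1)(b+2)$ and $f_F=3(a+1)(b+1)$. Decomposing under $\mathrm{Sym}_{a+1}\times\mathrm{Sym}_{b+1}$, we find that $M_z$ has characteristic polynomial
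\[
X^b(X-1)^{ab}(X-a-2)^b(X-b-2)^a\big(X^2-(a+b+3)X+(a+1)(b+1)\big).
\]
Hence $k=(a+1)(b+1)$. With $a_0=t-a$ and $b_0=s-b$, equation \eqref{E:4} becomes
\[
(st-1)a_0b_0=s(s+1)(t-1)a_0+t(t+1)(s-1)b_0.
\]
By duality we may take $s\le t$. Then $(st-1)b_0\le(st-1)(s-1)<s(s+1)(t-1)$, which forces $a_0=b_0=0$. So (b) holds.

\smallskip
{\sc Case} $\Fix(z)$ is rich. Let its order be $(s',t')$, and put $v=s't'$, $w'=1+v+v^2$ and $h=s'^2+v+t'^2$. By (H4), $v^2\le st$.

Suppose that $s$ and $t$ are both even. If $x^z$ is at distance $6$ from $x$, then $z$ preserves one of the $t+1$ shortest paths between them. Thus every point is within distance $3$ of a fixed vertex. A ball of radius $3$ has at most $(s+1)(1+st)$ points, so $st<w/(1+st)\le f_P+f_L\le f_F\le6v^3$.

Now suppose that $s$ and $t$ are not both even. The product $h$ of the two eigenvalues $s'+t'\pm\sqrt v$ of $M_z$ is odd, and $(s'+1)(t'+1)$ is even. Hence $f_P-1-k=s'^3w'/h$, and dually $f_L-1-k=t'^3w'/h$. Also $f_F-f_P-f_L+1=v^3$. So \eqref{E:4} gives $st\le k\le f_P\le 6v^3$. Moreover $hk=hv(v+1)+w'v(s'+t')$, and substituting this in \eqref{E:4} yields
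\[
h(st-v)(st-v^2)=w'(ts'-st')(st'^2-ts'^2).
\]
The left side is nonnegative, so $t/s$ lies between $t'/s'$ and $(t'/s')^2$. Therefore $t^2=st\cdot t/s\ge\min(s't'^3,t'^4)\ge t'^3$, and dually $s^2\ge s'^3$.
\end{proof}

\section{Reduction to groups of Lie type}\label{S:red}

\begin{proposition}\label{P:AS}
A flag-transitive collineation group $G$ of a hexagon is almost simple.
\end{proposition}

\begin{proof}
Suppose first that $G$ has an elementary abelian normal $r$-subgroup $E\ne1$. If some element of $E$ maps a point to a collinear point, then for three lines $\ell_1,\ell_2,\ell_3$ on a point $x$ there are $g_i\in E$ with $x\ne x^{g_i}\in\ell_i$. Lemma~\ref{L:comm}(b) gives $x^{g_1g_2}=x=x^{g_1g_3}$, so $x^{g_2}=x^{g_3}$, which is absurd. By this and its dual, no element of $E$ maps a vertex to distance $2$. By connectivity, $E$ is then semiregular on points and on lines. So $r\nmid st$, and $r$ is odd by Theorem~\ref{T:inv}.

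Let $1\ne g\in E$. Then $n_0=n_1=0$, so \eqref{E:1} reads
\begin{equation}\label{E:5}
\kappa+\theta_+\chi_+(g)+\theta_-\chi_-(g)=0.
\end{equation}
Now $\gcd(s,t)$ divides $\theta_\pm$ and is coprime to $\kappa$. Hence $s$ and $t$ are coprime, and so are squares, and $u\ge6$. Also $\theta_+\not\equiv\theta_-\pmod r$. If $r\nmid\theta_\eps$, then Lemma~\ref{L:brauer} shows that $\chi_\eps(g)=-1$ when $r\mid w_{-\eps}$, and $\chi_\eps(g)=0$ otherwise. If this held for both signs, then \eqref{E:5} would give $\kappa\in\{0,\theta_+,\theta_-\}$, which is false. So there is a sign $\eps$ with $r\nmid\theta_\eps$ and $r\mid\theta_{-\eps}$.

If $s\equiv t\equiv-1\pmod r$, then $\theta_+\theta_-\equiv3$, so $r=3$, although $s$ is a square. Thus $r$ does not divide both $s+1$ and $t+1$, and so $|E|$ divides $w_+$ or $w_-$. By \eqref{E:2} and \eqref{E:5},
\[
n_2=\kappa w_\eps+2\eps u\theta_\eps\chi_\eps(g).
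\]
This number is independent of $g$, and $0<n_2\le\kappa w_+$. Each pair $(g,x)$ with $x^g$ at distance $4$ from $x$ determines a flag, the first edge of the path from $x$ to $x^g$. By flag-transitivity, $(|E|-1)n_2$ is a multiple of $\kappa w_+w_-$. Hence $|E|>w_-$, and so $|E|=w_+$ and $(w_+-1)n_2=\kappa w_+w_-$. If $\eps=+$, then $\chi_+(g)=0$ and $w_+-1=w_-$, which is false. If $\eps=-$, then $\chi_-(g)=-1$ and $2u^2(u+1)\theta_-=\kappa w_-$. So $u^2\mid\kappa$, contrary to $u^2<\kappa<2u^2$.

Thus the socle of $G$ is a product $T_1\times\dots\times T_k$ of nonabelian simple groups. For a flag $(x,\ell)$, let $I(x,\ell)$ be the set of $i$ such that some element of $T_i$ fixes $\ell$ and moves $x$. An involution of $T_1$ fixes some vertex and moves one of its neighbours. So, after dualising if necessary, every $I(x,\ell)$ is nonempty. By Lemma~\ref{L:comm}(b), the sets $I(x,\ell)$ for fixed $x$ are all equal to a single set $\{i(x)\}$. Call $i(x)$ the label of $x$, and let $z\in T_j$ be an involution. If $z$ fixes a line, then it fixes every point on that line with label different from $j$. If $z$ fixes such a point, then it fixes every line on that point, by Lemma~\ref{L:comm}(a).

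Suppose that the labels are not all equal. Then each line carries at least two labels, each occurring equally often and at least twice. So $s\ge3$, and $\Fix(z)$ is rich of order $(s',t)$ with $s'\ge(s-1)/2$. By (H4), $s\ge s'^2t\ge(s-1)^2/2$. Hence $s=3$, and Theorem~\ref{T:inv}(c) gives $t^3\le t^2$, a contradiction. So all points have the same label $i$. For $j\ne i$, the involution $z$ would fix every vertex. Therefore $k=1$.
\end{proof}

\begin{lemma}\label{L:rank}
If $G$ is as in Proposition~$\ref{P:AS}$ and $st$ is large enough, then the socle $T$ of $G$ is of Lie type and has bounded rank.
\end{lemma}

\begin{proof}
By Theorem~\ref{T:inv}, an involution $z\in T$ fixes $O((st)^2)$ flags. Every flag is fixed by a conjugate of $z$, so $st=O(|z^G|)$. By Lemma~\ref{L:ab}(b), abelian subgroups of $G$ have order at most $|z^G|^{O(1)}$. If $T=\mathrm{Alt}_n$, we can choose $z$ with $|z^G|\le n^4$, and $T$ has an abelian subgroup of order at least $2^{n/2-2}$. If $T$ is classical of large dimension $n$ over $\F_q$, we can choose $z$ with $|z^G|\le q^{O(n)}$, and $T$ has an abelian subgroup of order at least $q^{n^2/9}$. So $n$ is bounded in both cases. Since $|T|$ tends to infinity with $st$, the classification of the finite simple groups gives the result.
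\end{proof}

Call a pair $(\Gamma,G)$, with $G$ flag-transitive on the hexagon $\Gamma$, a \emph{counterexample} if the conclusion of Theorem~\ref{T:main} fails. If the theorem is false, then we are in the following situation, which we assume until Section~\ref{S:end}.

\begin{hypothesis}\label{H}
There is a sequence of counterexamples $(\Gamma,G)$ with $st\to\infty$, whose socles $T$ have a fixed Lie type. Subject to this, the rank $\rho$ of the underlying simple algebraic group is as small as possible.
\end{hypothesis}

Let $p$ be the characteristic and $N$ the number of positive roots of the algebraic group. Define $q$ by $|T|_p=q^N$. (So the field has order $q^2$ for Suzuki and Ree groups.) Then $q\to\infty$, $|T|=q^{2N+\rho+o(1)}$ and $|G:T|=q^{o(1)}$. All assertions refer to sufficiently late members of the sequence, and \emph{bounded} means bounded along the sequence. We pass to subsequences freely, and write $\delta(a)$ for the limit of $\log_qa$. As $T$ acts faithfully on the flags, and $G$ transitively,
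\begin{equation}\label{E:dim}
0<3\delta(st)\le 2N+\rho.
\end{equation}
By (H3), both $\delta(s)$ and $\delta(t)$ are positive.

Fix a flag $(x,\ell)$, and put $A=T_x$, $B=T_\ell$ and $C=A\cap B$. Since $T\trianglelefteq G$, the groups $A$ and $B$ are proper subgroups of $T$. Let $R$ be a Sylow $p$-subgroup of $C$, and $U$ a Sylow $p$-subgroup of $T$ containing $R$. Then $U\cap C=R$.

We use the standard theory of parabolic and root subgroups~\cite[Chapters~2 and~3]{GLS}, Dickson's list of subgroups of $\PSL_2(q)$, and the following theorem of Larsen and Pink~\cite[Theorem~0.2]{LP}.

\smallskip
(LP) A finite linear group of bounded dimension in characteristic $p$ has normal subgroups $X_3\le X_2\le X_1$ such that $X_1$ has bounded index, $X_1/X_2$ is a direct product of simple groups of Lie type in characteristic $p$, $X_2/X_3$ is an abelian $p'$-group, and $X_3$ is a $p$-group.

\smallskip
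An abelian $p'$-subgroup of a group of Lie type normalises a maximal torus. So (LP) shows that a $p'$-subgroup of $T$ has a normal subgroup of bounded index lying in a torus.

\section{Two-dimensional linear groups}\label{S:L2}

\begin{lemma}\label{L:tree}
Let $K=\PSL_2(q)$, with $q$ odd and large, act on a weak hexagon so that the fixed subgraph of each involution is a tree. Then $K$ fixes a vertex.
\end{lemma}

\begin{proof}
Suppose not. For an involution $i$, let $c_i$ be the centre of $\Fix(i)$. The stabiliser of $c_i$ is the maximal subgroup $C_K(i)$, so the $c_i$ are $q(q\pm1)/2$ distinct vertices of the same type.

If $j\ne i$ commutes with $i$, then $j$ fixes $c_i$, so $c_i$ and $c_j$ are at distance $2$. Let $e$ be their common neighbour. As there are no $6$-cycles, $e$ is also adjacent to $c_{ij}$, so $K_e$ contains $\mathrm{Alt}_4$. By Dickson's list, $|K_e\cap C_K(i)|=O(\sqrt q)$. Now $i$ commutes with $(q\mp1)/2$ other involutions, and those giving the same vertex $e$ lie in $K_e\cap C_K(i)$. So there are at least $3(q/2)^2(1-o(1))$ paths of length $5$ from $e$ which end at one of the vertices $c_k$. Their ends are distinct, since the girth is $12$. This is too many.
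\end{proof}

\begin{lemma}\label{L:few}
Let $T=\PSL_2(q)$, $\PSL_3(q)$ or $\PSU_3(q)$ with $q$ odd. Suppose that $g\in T$ has order $2$ or $4$, and that $C_T(g)$ has an abelian subgroup of index at most $2$. Then $\Fix(g)$ is not rich.
\end{lemma}

\begin{proof}
A Sylow $2$-subgroup of $C$ has an abelian subgroup of rank at most $2$ and index at most $2$. So $C$ has boundedly many classes of elements of order $2$ or $4$. The orbits of $C_G(g)$ on the flags of $\Fix(g)$ correspond to the $G_{x,\ell}$-classes in $g^G\cap C$. Hence an abelian group has only $q^{o(1)}$ orbits on these flags. If $\Fix(g)$ were rich, then $\delta(v(\Fix(g)))>0$ by Theorem~\ref{T:inv}(c) and (H6), contrary to Lemma~\ref{L:ab}(a).
\end{proof}

\begin{proposition}\label{P:L2}
The group $T$ is not $\PSL_2(q)$ with $q$ odd.
\end{proposition}

\begin{proof}
Suppose that it is, and let $z\in T$ be an involution. By Lemmas~\ref{L:tree} and~\ref{L:few}, Theorem~\ref{T:inv}(b) holds. The flags of $\Fix(z)$ are of three kinds, according as they contain a hub point, a hub line or no hub, and there are $\kappa$ of each kind. So the involutions of $C$ fall into three $C$-invariant sets, according to the kind of $(x,\ell)$, and by double counting each set has size $|z^G|/w$. A subgroup of $T$ with at least three classes of involutions is dihedral, with classes of sizes $1,k,k$. Hence $k=1$ and $w=|z^G|=q(q\pm1)/2$. But then $q$ divides $w_+$ or $w_-$, and so $w\ge q^2w_-/w_+=q^2(1-o(1))$, a contradiction.
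\end{proof}

\section{Parabolic stabilisers}\label{S:par}

Here $H$ denotes a Cartan subgroup of $T$, and $X_\alpha$ the associated root groups. For a parabolic subgroup $P$ we write $P^*=O^{p'}(P)$. A subgroup of $T$ containing a Sylow $p$-subgroup lies between $P^*$ and $P$ for some parabolic $P$, by~\cite[(2.6)]{Sei}.

\begin{lemma}\label{L:root}
Let $(y,\ell')$ be a flag, and let $\alpha\ne\pm\beta$ be roots. Suppose that $X_\alpha$ fixes $y$ and $|\ell'^{X_\alpha}|\ge|X_\alpha|^{2/3}$, and that $X_\beta$ fixes $\ell'$ and $|y^{X_\beta}|=|X_\beta|$. Then $T$ has type $G_2$, ${}^3D_4$ or ${}^2F_4$.
\end{lemma}

\begin{proof}
For all other types, the commutator relations show that $Y=\langle X_\alpha,X_\beta\rangle$ has order at most $|X_\alpha|^2|X_\beta|^2$. The $Y$-orbit of $(y,\ell')$ is a graph with degrees at least $|X_\alpha|^{2/3}$ and $|X_\beta|$. By (H2), it has at least $|X_\alpha|^2|X_\beta|^3(1-o(1))$ edges, which exceeds $|Y|$.
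\end{proof}

\begin{proposition}\label{P:U}
We have $R\ne U$.
\end{proposition}

\begin{proof}
Suppose that $R=U$. Then $P_I^*\le A\le P_I$ and $P_J^*\le B\le P_J$ for proper sets $I,J$ of simple roots.

Assume that $I\subseteq J$. Then $P_I^*$ fixes $\ell$ and is normal in $G_x$, so it fixes all the lines on $x$, and hence so does $U$. As $t\to\infty$, the stabilisers in $T$ of two of these lines contain the same $P_K^*$ as a normal subgroup of $p'$-index. This group $P_K^*$ fixes $x$, and so by conjugacy $P_J^*$ fixes $x$. Thus $I=J$, and $P_I^*$ is normal in $\langle G_x,G_\ell\rangle=G$, which is impossible. Similarly $J\not\subseteq I$.

Take $\alpha\in I\setminus J$ and $\beta\in J\setminus I$. Lemma~\ref{L:root}, applied to $-\alpha$ and $-\beta$, shows that $T$ has type $G_2$, ${}^3D_4$ or ${}^2F_4$. So $I=\{\alpha\}$ and $J=\{\beta\}$. As $P_J^*$ moves $x$, the only line on $x$ that it fixes is $\ell$. The group $H\cap P_I^*$ fixes $x$ and normalises $P_J^*$, so it fixes $\ell$. Likewise $H\cap P_J^*\le C$. These two groups generate $H$, and so $A=P_I$ and $B=P_J$.

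The orbits of $A$ on the lines through $x$ all have length $|P_I:P_I\cap P_J|$, which is prime to $p$. So each contains a line fixed by $U$. Its stabiliser in $T$ is a maximal parabolic subgroup containing $U$ and different from $A$, so is $P_J$, and the line is $\ell$. Thus $A$ is transitive on the lines through $x$, and dually $B$ is transitive on the points of $\ell$. Hence $\Gamma$ is the building of $T$. As $\Gamma$ is a hexagon, $T=G_2(q)$ or ${}^3D_4(q)$, and $(\Gamma,G)$ is not a counterexample.
\end{proof}

So no Sylow $p$-subgroup of $T$ fixes a flag. The next lemma is the inductive step.

\begin{lemma}\label{L:rad}
Let $D\ne1$ be a $p$-subgroup of $T$ such that $\Delta=\Fix(D)$ is rich and $N_G(D)$ is flag-transitive on $\Delta$. Then $\Delta$ is planar, from a plane of order $n$ with $p=n^2+n+1$, and $N_G(D)$ induces a group of Frobenius type.
\end{lemma}

\begin{proof}
Suppose not. By Proposition~\ref{P:AS} and Lemma~\ref{L:plane}, every collineation group of $\Delta$ containing the group induced by $N_G(D)$ has trivial $O_p$. So $O_p(N_T(D))$ acts trivially on $\Delta$, and we may replace $D$ by this subgroup. After finitely many steps $D=O_p(N_T(D))$. By the Borel--Tits theorem, $P=N_T(D)$ is then parabolic with unipotent radical $D$.

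Now $P^*/D$ is trivial or a central product of quasisimple groups of Lie type in characteristic $p$, of unbounded order and of rank less than $\rho$. Its image in the group $X$ induced by $N_G(D)$ is normal. So either this image is trivial, or $X$ is almost simple and the image is its socle. In the second case $\Delta$ arises from the natural plane or hexagon of the socle, by Lemma~\ref{L:plane} if $\Delta$ is planar, and by the minimality of $\rho$ if $\Delta$ is thick. In every case a Sylow $p$-subgroup of $P^*$ fixes a flag of $\Delta$, contradicting Proposition~\ref{P:U}.
\end{proof}

\begin{proposition}\label{P:st}
If $R\ne1$, then $p\nmid st$.
\end{proposition}

\begin{proof}
Suppose otherwise. By duality we may assume that $p\mid s$. Then the number of points is prime to $p$, so $A$ contains a Sylow $p$-subgroup of $T$. As $C$ does not, $p\mid t+1$. In $\Fix(R)$, points have degree $0$ and lines have degree $1$ modulo $p$, and $N_G(R)$ is flag-transitive by Lemma~\ref{L:witt}. If $\Fix(R)$ were a weak hexagon, it would be rich with $p\mid v(\Fix(R))$, contrary to Lemma~\ref{L:rad}. So it is a flag-transitive tree, and hence a star with centre $x$.

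Let $P^*\le A\le P$ with $P$ parabolic. Then $x$ is the only point fixed by $P^*$, so $G_x=N_G(P)$ and $A=P$. We may therefore identify the points with the $G$-conjugates of $P$. Any two parabolic subgroups contain a common Cartan subgroup, so some Cartan subgroup $H$ fixes two points of $\ell$, one of them $x$. Let $U_0$ be a Sylow $p$-subgroup of $P$ normalised by $H$. Then $H$ fixes boundedly many points, $N_G(H)$ permutes them transitively, and by the Bruhat decomposition each $U_0$-orbit on points contains one of them. The Lie rank of $T$ is at least $2$, as otherwise $T$ would be $2$-transitive on points.

\smallskip
{\sc Case} $T$ has type $G_2$, ${}^3D_4$ or ${}^2F_4$. Here $H$ fixes $6$, $8$, $12$ or $16$ points. If $\Fix(H)$ were a tree, then by transitivity all its points would lie on one line, and then every other point of $\Gamma$ would be collinear with $x$. So $\Fix(H)$ is a point-transitive weak hexagon, and is therefore rich or an apartment. A rich weak hexagon has $14$ or at least $21$ points, so $H$ fixes six points. Thus $T=G_2(q)$ or ${}^3D_4(q)$, the subgroup $P$ is maximal, and $T$ has rank $4$ on points. Collinearity is then the nontrivial orbital of least valency, both in $\Gamma$ and in the classical hexagon on the same point set. Lines are maximal cliques, so the two hexagons coincide, a contradiction.

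\smallskip
{\sc Case} $T$ has any other type. Let $V$ be the stabiliser of $\ell$ in $U_0$. Since $C_{U_0}(H)=1$ and $p\nmid|H|$, the only $H$-fixed line in $\ell^{U_0}$ is $\ell$. Let $y'\ne x$ be a point of $\ell$, and choose $g\in U_0$ such that $H$ fixes $y'^g$. Then $H$ fixes $\ell^g$, so $g\in V$. Hence each $V$-orbit on $\ell$ contains an $H$-fixed point. As $s\to\infty$, the group $V$ moves some $H$-fixed point $y$ of $\ell$.

By coprime action, $V$ is generated by the subgroups $C_V(H_0)$ with $H/H_0$ cyclic. Each of these lies in a single root group, because $H$ induces a noncyclic group on any two $H$-composition factors belonging to independent roots. So some element of $V\cap X_\beta$ moves $y$, for some root $\beta$. As $T_y$ is a parabolic subgroup containing $H$, we have $X_\beta\cap T_y=1$ and $X_{-\beta}\le T_y$. The group $\langle X_\beta,X_{-\beta}\rangle$ is $2$-transitive on the orbit of $y$. So this orbit is a clique containing two points of $\ell$, and hence $X_\beta$ and $X_{-\beta}$ fix $\ell$.

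The group $T_y^*$ does not fix $\ell$, by Proposition~\ref{P:U}, and it is generated by root groups. So some $X_\alpha\le T_y$ moves $\ell$, and $\alpha\ne\pm\beta$. The stabiliser of $\ell$ in $X_\alpha$ is a proper $H$-invariant subgroup. It is therefore trivial, or is the centre of a unitary root group of order $q^3$. In either case its index is at least $|X_\alpha|^{2/3}$, contrary to Lemma~\ref{L:root}.
\end{proof}

\section{Flag stabilisers of order prime to the characteristic}\label{S:R1}

\begin{proposition}\label{P:R1}
We have $R\ne1$.
\end{proposition}

\begin{proof}
Suppose that $R=1$. Then $p$ is odd by Theorem~\ref{T:inv}, so $N>\rho$ by Proposition~\ref{P:L2}. Also $q^N$ divides $\kappa w$. If $p=3$, or $p\nmid w$, or $p\nmid\kappa$, then $q^N\le3\kappa$ or $q^N\le w_+$. This gives $\delta(st)\ge N$, contradicting \eqref{E:dim}. So $p>3$, and $p$ divides both $w$ and $\kappa$. If $s\equiv t\equiv-1\pmod p$ then $w\equiv3$. So by duality we may assume that $p\nmid t+1$. Then $A$ is a $p'$-group, and no nontrivial $p$-element of $T$ fixes a point.

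Let $Y\le T$ be a central product of quasisimple groups of Lie type in characteristic $p$, with $|Y|_p=q^k$. By (LP), a $p'$-subgroup of $Y$ has index at least $q^{2k-o(1)}$. Hence
\begin{equation}\label{E:orb}
\text{every $Y$-orbit on points or flags has length at least $q^{2k-o(1)}$.}
\end{equation}
Suppose that $Y$ preserves a thick subhexagon $\Delta$ of order $(s',t')$, and commutes with an involution of $\Delta$ whose fixed subgraph is not rich. By Theorem~\ref{T:inv}, $Y$ preserves a set of $s'+1$ points: either the hub points, or the points on the centre of a tree, which must be a line. So, using (H3),
\begin{equation}\label{E:big}
\delta(s')\ge2k\qquad\text{and}\qquad 3\delta(v(\Delta))\ge8k.
\end{equation}
Let $K\cong\SL_2(q)$ be generated by two opposite long root subgroups, with central involution $z$, and let $\overline K=K/\langle z\rangle$.

\smallskip
{\sc Case} 1: $T\ne\PSL_3(q),\PSU_3(q)$. Let $L=O^{p'}(C_T(K))$ and $|L|_p=q^m$. Table~\ref{T:L} shows that
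\begin{equation}\label{E:tab}
3\delta(st)\le2N+\rho<8(m+1)\le16m.
\end{equation}

\begin{table}[!ht]
\caption{The subgroup $L$, by the type of the algebraic group.}\label{T:L}
\begin{tabular}{llll}
\toprule
Type & Type of $L$ & $m$ & $2N+\rho$\\
\midrule
$A_\rho$, $\rho\ge3$ & $A_{\rho-2}$ & $(\rho-1)(\rho-2)/2$ & $\rho^2+2\rho$\\
$B_\rho$, $\rho\ge3$ & $A_1B_{\rho-2}$ & $1+(\rho-2)^2$ & $2\rho^2+\rho$\\
$C_\rho$, $\rho\ge2$ & $C_{\rho-1}$ & $(\rho-1)^2$ & $2\rho^2+\rho$\\
$D_\rho$, $\rho\ge4$ & $A_1D_{\rho-2}$ & $1+(\rho-2)(\rho-3)$ & $2\rho^2-\rho$\\
$G_2$, $F_4$ & $A_1$, $C_3$ & $1$, $9$ & $14$, $52$\\
$E_6$, $E_7$, $E_8$ & $A_5$, $D_6$, $E_7$ & $15$, $30$, $63$ & $78$, $133$, $248$\\
\bottomrule
\end{tabular}
\end{table}

By \eqref{E:big} with $Y=KL$, and \eqref{E:tab}, the graph $\Delta_1=\Fix(z)$ is rich. By (H4), $\delta(st)\ge2\delta(v(\Delta_1))$. The simple group $\overline K$ acts faithfully on $\Delta_1$. Let $i,j$ be distinct commuting involutions of $\overline K$, and note that their centralisers generate $\overline K$.

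We claim that the fixed subgraph $\Delta_2$ of $i$ in $\Delta_1$ is rich. Suppose not. If $\Delta_1$ is thick, then \eqref{E:big} with $Y=L$ gives $3\delta(st)\ge16m$, contrary to \eqref{E:tab}. So $\Delta_1$ arises from a plane of order $n$. The perfect group $KL$ acts on this plane by collineations, and $i,j$ are perspectivities. Now $L$ fixes the centre of $i$ and the axis of $j$, so these are not incident. As $j$ fixes the centre of $i$, the two centres coincide. Hence $KL$ fixes this centre, and permutes the $n+1$ flags of $\Delta_1$ containing it. By \eqref{E:orb}, $3\delta(st)\ge6\delta(n)\ge12(m+1)$, again contrary to \eqref{E:tab}. This proves the claim.

Put $v=v(\Delta_2)$, so that $\delta(st)\ge4\delta(v)$. If $j$ acted trivially on $\Delta_2$, then $\Delta_2$ would also be the fixed subgraph of $j$ in $\Delta_1$. It would then be preserved by $\overline K$, and so fixed pointwise by $\overline K$, which is impossible. Thus $j$ induces an involution on $\Delta_2$, commuting with $L$. In every case $L$ preserves a nonempty set of $O(v^{3/2})$ points or flags. If the fixed subgraph of $j$ is rich, take its flags. If not, and $\Delta_2$ is thick, take the set used for \eqref{E:big}. If $j$ is a perspectivity, take the flags at its centre, and if $j$ is a polarity, take the flags containing a vertex fixed by $j$. Hence $\frac32\delta(v)\ge2m$ by \eqref{E:orb}, and $3\delta(st)\ge16m$. This contradicts \eqref{E:tab}.

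\smallskip
{\sc Case} 2: $T=\PSL_3(q)$ or $\PSU_3(q)$. All involutions of $T$ are conjugate, and $\delta(|z^G|)=4$. Suppose that $\Delta=\Fix(z)$ is not rich. Then $\delta(s)\ge2$ by \eqref{E:big}. If $\Delta$ is a tree, then $C_G(z)$ fixes a line, so $s^3\le(t+1)w\le|z^G|$. If $\Delta$ is digonal, then it has $3\kappa$ flags, so $s^{8/3}\le w\le3|z^G|$. Both are impossible. So $\Delta$ is rich, of order $(s',t')$ say, and $\delta(s't')\le\frac12\delta(st)\le\frac43$. As before, $\overline K$ acts faithfully on $\Delta$.

Suppose that $st$ is even, so that $s't'$ is even. An involution of $\overline K$ is induced by an element of order $4$ whose centraliser in $T$ is abelian. By Lemma~\ref{L:few}, its fixed subgraph is not rich, and so it is a tree by Theorem~\ref{T:inv} and (H6). By Lemma~\ref{L:tree}, $K$ fixes a vertex of $\Delta$. Then $\delta(s't')\ge2$ by \eqref{E:orb}, a contradiction.

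So $st$ is odd, and $t'^3\le t^2$. Let $A_0$ be a normal subgroup of $A$ of bounded index lying in a torus. The orbit $\ell^{A_0}$ has length $tq^{-o(1)}$, which exceeds $t'+1$. Hence $A_0\ne1$, and no involution of $C$ centralises $A_0$. Over the algebraic closure, the preimage of $A_0$ has two or three weight spaces on the natural module, and $A$ permutes them. If there were two, then $A$ would centralise $A_0$, although $C$ contains an involution. So there are three, and a Sylow $2$-subgroup of $C$ embeds in $\mathrm{Sym}_3$, and has order $2$.

By Lemma~\ref{L:witt}, $C_G(z)$ is flag-transitive on $\Delta$. The group it induces has $\PSL_2(q)$ as its only nonabelian composition factor. This contradicts Lemma~\ref{L:plane} if $\Delta$ is planar. If $\Delta$ is thick, it contradicts Proposition~\ref{P:AS} and the minimality of $\rho$.
\end{proof}

\section{Parameters prime to the characteristic}\label{S:coprime}

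We now know that $1\ne R\ne U$ and $p\nmid st$. For $1\ne D\le R$, no vertex of $\Fix(D)$ has degree $1$, so $\Fix(D)$ is a weak hexagon. If $D$ is weakly closed in $R$, then by Lemmas~\ref{L:witt} and~\ref{L:rad}, either $\Fix(D)$ is an apartment or the conclusion of Lemma~\ref{L:rad} holds.

In particular this applies to $\Sigma=\Fix(R)$. The Sylow $p$-subgroups of $N_T(R)/R$ are nontrivial and semiregular on the flags of $\Sigma$. So, up to duality, one of the following holds:
\begin{enumerate}[(i)]
\item $\Sigma$ is an apartment, $p\in\{2,3\}$, and $s\equiv t\equiv1\pmod p$; or
\item $\Sigma$ has order $(1,n)$ with $p=n^2+n+1$, the group $N_G(R)$ induces a group of Frobenius type, and $s\equiv1$, $t\equiv n\pmod p$.
\end{enumerate}
Moreover
\begin{equation}\label{E:norm}
|N_T(R):R|_p=p\ \text{ if $p$ is odd},\qquad |N_T(R):R|_2\le4\ \text{ if $p=2$}.
\end{equation}

\subsection{Odd characteristic}

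Here $p\nmid s+1$, so $R$ is a Sylow $p$-subgroup of $B$.

\begin{lemma}\label{L:Op}
If $p>3$, then $O_p(B)=1$. If $p=3$, then $O_p(B)\cap Z(U)=1$.
\end{lemma}

\begin{proof}
Let $g\ne1$ lie in the group in question. As $O_p(B)$ lies in $R$ and is normal in $G_\ell$, it fixes every point of $\ell$. If $p>3$, then $\Fix(g)$ is rich because it contains $\Sigma$. If $p=3$, then $N_U(R)$ centralises $g$ and induces a rotation of order $3$ on $\Sigma$. So $\Fix(g)$ has two lines of degree $s+1$ at distance $4$, and is again rich.

Let $D$ be generated by all elements of $R$ whose fixed subgraph is rich with $s+1$ points on each line. Then $D$ is nontrivial and weakly closed in $R$, and it fixes every point of $\ell$. So $\Fix(D)$ is planar of order $(s,1)$, with $p=s^2+s+1$. This is impossible, as $s\equiv1\pmod p$.
\end{proof}

\begin{proposition}\label{P:odd}
We have $p=2$.
\end{proposition}

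\begin{proof}
Suppose that $p$ is odd. We may assume that $p$ is constant or tends to infinity.

\smallskip
{\sc Case} $p$ is constant. If $T={}^2G_2(q^2)$, then $\kappa w$ has $3$-part $3$, so $|U:R|=3$. By Kleidman's list of maximal subgroups~\cite{Kl}, $B$ lies in a Borel subgroup. So $R=O_3(B)$, contrary to Lemma~\ref{L:Op}.

For the other types, let $Z\le Z(U)$ be a long root subgroup, of order $q$, and let $Z_0=Z\cap R$. By \eqref{E:norm}, $|Z_0|\ge q/p>\sqrt q$. By Lemma~\ref{L:Op} and the Baer--Suzuki theorem, there is $b\in B$ such that $\langle Z_0,Z_0^b\rangle$ is not a $p$-group. Then $K=\langle Z,Z^b\rangle\cong\SL_2(q)$, and by Dickson's list $K=\langle Z_0,Z_0^b\rangle\le B$.

Let $Q=O_p(N_T(Z))$. Then $Q/Z$ is an $\F_q$-space on which $U$ acts linearly, and on which a Cartan subgroup of $K$ induces all nonzero scalars. As $R$ is a Sylow $p$-subgroup of $N_B(Z)$, we have $Q\cap B=Q\cap R$, and so $(Q\cap R)/Z$ is an $\F_q$-subspace. If it is proper, then $R$ centralises a nonzero $\F_q$-subspace of $Q/(Q\cap R)$. The preimage of this subspace normalises $R$, so $|N_U(R):R|\ge q$, contrary to \eqref{E:norm}. Hence $B$ contains $Q$, and also its conjugates under $K$, which include an opposite unipotent radical. So $B=T$, a contradiction.

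\smallskip
{\sc Case} $p\to\infty$. Here (ii) holds and $O_p(B)=1$. Apply (LP) to $B$. Since $p$ is large, the $p$-elements of $B$ lie in $X_1$, and they centralise $X_2$ because they fix each of its weight spaces. So $E=O^{p'}(B)$ is a central product of quasisimple groups of Lie type in characteristic $p$, with Sylow subgroup $R$.

Let $a$ generate $\F_p^\times$. Take a homomorphism $\SL_2(p)\to E$ which is principal in each factor (see~\cite{Ser}), and let $g$ be the image of $\mathrm{diag}(a,a^{-1})$. We may arrange that $g$ normalises $R$, and it then acts on the root factors of height $h$ in $R$ as multiplication by $a^{2h}$. The numbers $h$ are positive and bounded.

Let $\fg$ be the Lie algebra of the adjoint algebraic group underlying $T$. The composition factors of $\fg$ for $\SL_2(p)$ have highest weights less than $\dim\fg$. So $g$ has eigenspaces $\fg_k$ with eigenvalues $a^k$, where $|k|<\dim\fg$. As $p$ is large, these form a $\Z$-grading of $\fg$, which is stable under the Frobenius map. It therefore defines a parabolic subgroup of $T$, whose unipotent radical $Q$ consists of the exponentials of the rational elements of $\bigoplus_{k>0}\fg_k$. Also $\log R$ is an $\F_p$-subspace of $\fg$, on which $g$ has the eigenvalues $a^{2h}$. Hence $R\le Q$.

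If $R=Q$, then $N_T(R)^*/R$ is perfect. It acts trivially on $\Sigma$, as the group induced there is soluble, and this contradicts Proposition~\ref{P:U}. So $N_Q(R)/R$ has order $p$ and acts faithfully on $\Sigma$, and $g$ acts on it as multiplication by $a^k$ for some $k$ with $0<k<\dim\fg$. But $g$ fixes $\ell$, which has only two points in $\Sigma$, and the induced group is regular on flags. So $g^2$ is trivial on $\Sigma$, and $a^{2k}=1$. This is false for large $p$.
\end{proof}

\subsection{Even characteristic}

Now $s$ and $t$ are odd, and $\Sigma$ is an apartment. The first lemma concerns an arbitrary rich weak hexagon.

\begin{lemma}\label{L:elem}
Let $\Delta$ be rich with odd parameters, and let $E$ be an elementary abelian $2$-group of collineations fixing a flag. Let $E_0$ be maximal among the subgroups of $E$ with rich fixed subgraph, and let $\Delta_0=\Fix(E_0)$ have order $(s_0,t_0)$.
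\begin{enumerate}[{\rm (a)}]
\item Either $E=E_0$; or $|E:E_0|=4$ and $\Fix(E)$ is an apartment; or $\Fix(E)$ is a full digonal subhexagon of $\Delta_0$, and $|E:E_0|$ divides both $s_0-1$ and $t_0-1$.
\item A chain of subgroups of $E$ with distinct fixed subgraphs has length $O(\log\log v(\Delta))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) All degrees in $\Fix(E)$ are even, so it contains an apartment $\Sigma_0$. By Theorem~\ref{T:inv} and (H6), each element of $E\setminus E_0$ has a full digonal fixed subgraph in $\Delta_0$. Such a subgraph is determined by its hubs on $\Sigma_0$, for which there are three choices, and two different ones meet in $\Sigma_0$. So $E/E_0$ is the union of three subgroups which pairwise meet trivially. Hence it equals one of them, or it is a four-group with fixed subgraph $\Sigma_0$. In the former case it acts semiregularly on the neighbours in $\Delta_0\setminus\Sigma_0$ of each vertex of $\Sigma_0$ which is not a hub.

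(b) The rich terms are bounded in number by (H4). Suppose that $E'<E$ have distinct fixed subgraphs, both digonal and not apartments. Choose $E_0'$ for $E'$, and then $E_0\ge E_0'$. By (a), $\Delta_0$ is properly contained in $\Delta_0'$. So (H4) bounds the number of such terms too, since $v(\Delta_0)$ is the product $ab$ of the parameters of $\Fix(E)$ in (H1).
\end{proof}

Let $H$ be a Cartan subgroup normalising $U$. Every $H$-composition factor of $U$ has order at least $q$.

\begin{lemma}\label{L:short}
Let $Y_0\lhd Y$ be $H$-invariant subgroups of $U$ such that $Y/Y_0$ is an irreducible $\F_2H$-module and $\Fix(Y_0)$ is rich. (We allow $Y_0=1$.) If $Y_0\le D\le Y$, with $|Y:D|\le4$, and $D$ fixes a flag, then $\Fix(Y)=\Fix(D)$.
\end{lemma}

\begin{proof}
We may assume that $D$ is the kernel of $Y$ on $\Fix(D)$. If $D\ne Y$, then the $H$-conjugates of $D$ intersect in $Y_0$. So there is a chain $D=D_1>D_2>\dots>Y_0$, with $D_{i+1}=D_i\cap D^{h_i}$ for suitable $h_i\in H$, which has at least $\frac12\log_2q$ terms. Now $D_{i+1}$ fixes $\Fix(D^{h_i})$ pointwise and $D_i$ does not, so the fixed subgraphs are distinct. But $D/Y_0$ acts on $\Fix(Y_0)$, and Lemma~\ref{L:elem}(b) bounds the length by $O(\log\log q)$.
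\end{proof}

\begin{proposition}\label{P:even}
We have $p\ne2$.
\end{proposition}

\begin{proof}
Suppose that $p=2$. Let $1=U_0<U_1<\dots<U_k=U$ be part of a chief series of $UH$. Each factor $U_{i+1}/U_i$ is central in $U/U_i$ and irreducible for $H$. If $U_i\le R$ and $\Fix(U_i)$ is rich, then $U_{i+1}$ normalises $R$. So $|U_{i+1}:U_{i+1}\cap R|\le4$ by \eqref{E:norm}, and $U_{i+1}\le R$ by Lemma~\ref{L:short}. In particular $U_1\le R$.

We next show that $\Fix(U_1)$ is rich. We have $U_1\le E=\Omega_1(Z(R))$. The group $N_G(R)$ preserves $\Fix(E)$ and is flag-transitive on $\Sigma$, so it preserves no choice of hubs on $\Sigma$. Hence the third alternative of Lemma~\ref{L:elem}(a) does not occur for $E$. So $E$, and therefore $U_1$, has a subgroup of index at most $4$ with rich fixed subgraph. Now apply Lemma~\ref{L:short}.

Since $R\ne U$, there is a least $i$ such that $\Fix(U_{i+1})$ is not rich, and then $U_{i+1}\le R$. Apply Lemma~\ref{L:elem}(a) to $E=U_{i+1}/U_i$ acting on $\Fix(U_i)$. By Lemma~\ref{L:short}, $|E:E_0|>4$, and so $s_0\equiv t_0\equiv1\pmod 8$. Thus the number of flags of $\Delta_0$ is $4$ modulo $8$. As $E$ is central in $U/U_i$, the group $U$ preserves $\Delta_0$, and so it has an orbit of length at most $4$ on flags. Therefore $|U:R|\le4$.

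Finally, let $X\le U$ be a root group, so that $|X:X\cap R|\le4$. If $X$ is abelian, then it is an irreducible $H$-module, and $X\le R$ by Lemma~\ref{L:short}. Otherwise $X$ is of unitary or Suzuki type. Then $Z(X)$ and $X/Z(X)$ are irreducible, and $Z(X)$ is conjugate to $Z(U)=U_1$, so that $\Fix(Z(X))$ is rich. Two applications of Lemma~\ref{L:short} give $X\le R$. Hence $R=U$, a contradiction.
\end{proof}

\section{Flag-transitive generalised hexagons}\label{S:end}

\begin{proof}[Proof of Theorem~$\ref{T:main}$]
Suppose that there are counterexamples with $st$ arbitrarily large. By Proposition~\ref{P:AS} and Lemma~\ref{L:rank}, Hypothesis~\ref{H} holds. Propositions~\ref{P:U}, \ref{P:R1} and~\ref{P:st} show that $1\ne R\ne U$ and $p\nmid st$. Propositions~\ref{P:odd} and~\ref{P:even} then contradict each other.
\end{proof}

Conversely, $G_2(q)$ and ${}^3D_4(q)$ are flag-transitive on their hexagons. So Theorem~\ref{T:main} determines the groups as well as the geometries. The known properties of the classical examples give the following.

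\begin{corollary}
With finitely many exceptions, a flag-transitive finite thick generalised hexagon has order $(q,q)$, $(q,q^3)$ or $(q^3,q)$ for a prime power $q$, and each of its flag-transitive collineation groups is primitive and distance-transitive on points and on lines.
\end{corollary}

\end{document}
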